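\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\e}{\epsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\GL}{GL}

\begin{document}
\title{Groups with almost flat finite quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely generated residually finite group is virtually nilpotent
if the diameters of its finite quotients are bounded below by a fixed power of
their orders. This settles a conjecture of Guo and Tointon in a stronger form.

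We also show that the power cannot be replaced by any function of the form $n^{o(1)}$.
\end{abstract}

\maketitle

\section{Introduction}

A celebrated theorem of Gromov \cite{Gr} states that finitely generated groups of
polynomial growth are virtually nilpotent. Breuillard and Tointon \cite{BT},
building on \cite{BGT}, found an analogue for finite groups. Call a finite Cayley graph
\emph{almost flat} if its diameter is at least a fixed power of its size. They showed that
the underlying group then has a normal subgroup, contained in a small ball, modulo which it
has a nilpotent subgroup of bounded index and class.

What do almost flat quotients say about an infinite residually finite group?
A single chain of such quotients says little: by \cite{BT} and work of Khukhro and Valette \cite{KV},
there is such a chain precisely when a subgroup of finite index maps onto $\Z$.
Here we consider all the finite quotients at once.

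Throughout, $\Gamma$ is a group with a finite symmetric generating set $S$ containing $1$.
For a subgroup $L$ of finite index, let $\diam(\Gamma/L)$ be the least $r$ with $S^rL = \Gamma$.
If $\Gamma$ is virtually nilpotent then it has polynomial growth, so there are $c, \alpha > 0$ such that
\begin{equation}\label{flat}
\diam(\Gamma/L) \ge c\,|\Gamma:L|^{\alpha}
\end{equation}
for all proper subgroups $L$ of finite index. Guo and Tointon \cite{GT} conjectured that
this property characterizes the virtually nilpotent groups among the finitely generated
residually finite groups.

They proved the conjecture for polycyclic groups. Recently Guo \cite{Gu} proved it for
solvable groups and for linear groups, and showed that any counterexample has a finite index subgroup
all of whose finite quotients are solvable. Less is known if (\ref{flat}) is assumed only for
\emph{normal} subgroups $L$. Virtual nilpotency was deduced from this weaker assumption
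for residually torsion-free nilpotent groups in \cite{GT}, and for certain abelian-by-cyclic
groups in \cite{Gu}. As far as we know, even the polycyclic case was open.

Our main result needs only the weaker assumption, and it covers all finitely generated residually finite groups.

\begin{thm}\label{main}
Let $\Gamma$ be a finitely generated residually finite group, and let $c, \alpha > 0$.
Suppose $\diam(G) \ge c|G|^{\alpha}$ for every non-trivial finite quotient $G$ of $\Gamma$.
Then $\Gamma$ is virtually nilpotent, of Hirsch length at most $1/\alpha$.
\end{thm}

The groups $\Z^h$ show that the bound on the Hirsch length is sharp.

\begin{cor}\label{conj}
The Guo--Tointon conjecture holds: a finitely generated residually finite group is
virtually nilpotent if and only if, for some $c, \alpha > 0$, it satisfies (\ref{flat})
for all proper subgroups $L$ of finite index.
\end{cor}

There is also a probabilistic formulation. Consider the random walk on a finite quotient $G$
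whose steps are uniformly distributed in $S$. Let $\tau(G)$ be its mixing time, namely the first
time at which its total variation distance from the uniform distribution is at most $1/4$. Then
$\diam(G)/2 \le \tau(G) = O(\diam(G)^2 \log |G|)$, with an implied constant depending on $|S|$;
see \cite{DS}. Thus Theorem \ref{main} gives the following.

\begin{cor}
A finitely generated residually finite group is not virtually nilpotent if and only if it has
finite quotients $G$ of unbounded order with $\tau(G) \le |G|^{o(1)}$.
\end{cor}

We deduce Theorem \ref{main} from a result in which diameters do not appear.
For a finite group $X$, let $e(X)$ be the exponent of $X/X'$. If $\Gamma_i$ is a subgroup of $\Gamma$
and $G$ is a quotient of $\Gamma$, we write $G_i$ for the image of $\Gamma_i$ in $G$.

\begin{defn}\label{def}
A finitely generated group $\Gamma$ has \emph{large abelian sections} if there are a
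finite index normal subgroup $\Gamma_0$ and constants $C, D \ge 1$ such that
\[
|G| \le C\, e(G_0)^D
\]
for every finite quotient $G$ of $\Gamma$.
\end{defn}

\begin{thm}\label{alg}
A finitely generated residually finite group with large abelian sections is virtually nilpotent.
\end{thm}

For example, this applies if $|G:G'| \ge |G|^{\e}$ for some $\e > 0$ and all finite quotients $G$.

The passage from diameters to abelian sections rests on an idea from Shalev's work on
probabilistic identities \cite{Sh}. Let $\Gamma(S_n)$ denote the intersection of the kernels of all
homomorphisms from $\Gamma$ to the symmetric group $S_n$. It is a normal subgroup of finite index,
and it lies in every subgroup of index at most $n$. In \cite{Sh} a probabilistic hypothesis produces
centralizers of bounded index, which vary with the element and with the finite quotient. All of them
are replaced by the single subgroup $\Gamma(S_n)$, and one goes on to study the quotient by a centralizer.
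We apply this idea to the subgroups of bounded index provided by the theory of approximate groups,
and then to the centralizers of chief factors. The Classification of finite simple groups enters only
through the bound $|\Out(T)| = O(\log |T|)$ for simple groups $T$.

Shalom and Tao \cite{ST} showed that Gromov's theorem remains true under a slightly superpolynomial
growth bound. Our last result shows that Theorem \ref{main} admits no such improvement.

\begin{thm}\label{nogap}
Let $\e: \mathbb{N} \to (0,1]$ be any function tending to $0$. Then there is a $2$-generated
residually finite group $\Gamma$, which is not virtually nilpotent, such that
\[
\diam(G) \ge \tfrac{1}{12}\, |G|^{\e(|G|)}
\]
for every non-trivial finite quotient $G$ of $\Gamma$.
\end{thm}

\bigskip

\section{Proofs}

We first reduce Theorem \ref{main} to Theorem \ref{alg}. We then prove Theorem \ref{alg}, dealing in
turn with non-abelian chief factors, solvable groups, primitive quotients and $p$-quotients.
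Theorem \ref{nogap} is proved at the end. The terms of the lower central series and of the derived series
of a group $X$ are denoted by $\gamma_i(X)$ and $X^{(i)}$.

Two remarks on Definition \ref{def} will be used freely. First, the property passes to quotients of $\Gamma$.
Secondly, at the cost of increasing $C$, we may replace $\Gamma_0$ by any smaller finite index normal subgroup
$\Gamma_1$ of $\Gamma$, because $e(G_0)$ divides $|\Gamma_0:\Gamma_1|\, e(G_1)$.

A \emph{$K$-approximate group} is a finite symmetric subset $A$ of a group, containing $1$, such that
$A^2 \subseteq XA$ for a symmetric set $X \subseteq A^3$ of size at most $K$.
We need the theorem of Breuillard, Green and Tao \cite[Theorem 1.6]{BGT} in the following form.
For every $K$ there is $n$ such that, if $A$ is a $K$-approximate group in a group $G$, then there are
subgroups $H \lhd L \le G$ such that $H \subseteq A^4$, $L/H$ is nilpotent of class at most $n$, and $A$ is
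covered by at most $n$ left cosets of $L$. The way we apply it to a ball follows \cite{BT}.

\begin{prop}\label{reduce}
Suppose $\diam(G) \ge c|G|^{\alpha}$ for every non-trivial finite quotient $G$ of $\Gamma$.
Then $\Gamma$ has large abelian sections, with $\Gamma_0 = \Gamma(S_n)$ for some $n$ depending only on $\alpha$.
\end{prop}

\begin{proof}
Let $G$ be a finite quotient, let $\delta = \diam(G)$, and let $B(r)$ be the image of $S^r$ in $G$.
Quotients of bounded diameter have bounded order and are absorbed in the constant $C$.
So we may assume that $\delta$ is large. Then $|G| \le \delta^d$, where $d = 1 + 1/\alpha$.

Put $l = \lfloor \frac15 \log_5 \delta \rfloor$ and $r_i = 5^i \lceil \delta^{1/4} \rceil$ for $0 \le i \le l$.
The product of the $l$ ratios $|B(r_{i+1})|/|B(r_i)|$ is at most $\delta^d$.
Hence there is $r$ with $\delta^{1/4} \le r \le \delta^{1/2}$ and
\[
|B(5r)| \le K|B(r)|, \quad \text{where } K = 5^{6d}.
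\]
Let $X \subseteq B(4r)$ be maximal subject to the sets $xB(r)$, $x \in X$, being disjoint.
Then $|X| \le K$ and $B(4r) \subseteq XB(2r)$. Thus $A = B(2r)$ is a $2K$-approximate group.
Let $n, H, L$ be given by the theorem quoted above. Note that $n$ depends only on $\alpha$.

The sets $B(i)L$ increase strictly until they fill $G$. So if $|G:L| > n$, then $B(n)$ meets more than $n$ left
cosets of $L$. This is impossible, since $B(n) \subseteq A$ for large $\delta$. Therefore $|G:L| \le n$.

Set $\Gamma_0 = \Gamma(S_n)$. Then $G_0 \le L$, so the normal subgroup $N = \gamma_{n+1}(G_0)$ of $G$ satisfies
$N \le H \subseteq B(8r)$. It follows that
\[
\delta \le \diam(G/N) + 8r \le |G/N| + 8\delta^{1/2},
\]
and so $\delta \le 2|G/N|$.

Let $\Gamma_0$ be generated by $m$ elements. Then $\gamma_i(G_0)/\gamma_{i+1}(G_0)$ is generated by $m^i$ elements,
and its exponent divides $e(G_0)$. With $D_0 = m + m^2 + \cdots + m^n$ we obtain
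\[
|G| \le \delta^d \le \big(2\,|\Gamma:\Gamma_0|\, e(G_0)^{D_0}\big)^d,
\]
as required.
\end{proof}

Let $g(j)$ be the maximal order of an element of $S_j$. By a theorem of Landau, $\log g(j) = o(j)$.
For a finite group $X$, every element of $X \wr S_j$ has order at most $g(j)|X|$.

Under the assumption (\ref{flat}) for all subgroups, the conclusion of the next result is due to Guo \cite{Gu}.

\begin{prop}\label{prosol}
If $\Gamma$ has large abelian sections, then it has a finite index normal subgroup $\Gamma_1$ whose image
in every finite quotient of $\Gamma$ is solvable.
\end{prop}

\begin{proof}
Consider a finite quotient $G$ with a unique minimal normal subgroup $T^j$, where $T$ is non-abelian simple.
We claim that $|G|$ is bounded.

We may assume $G_0 \ne 1$. Then $T^j \le G_0'$. Since $G/T^j$ embeds in $\Out(T) \wr S_j$, and $e(G_0)$ is the
order of some element of $G_0/G_0'$, we have $e(G_0) \le g(j)|\Out(T)|$. Hence
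\[
j \log |T| \le \log C + D \log g(j) + D \log |\Out(T)|.
\]
As $|T|^j \to \infty$ the right-hand side is $o(j \log |T|)$. So $|T|^j$ is bounded.
Since $G \le \Aut(T^j)$, the claim follows. Let $m$ be the bound obtained, and set $\Gamma_1 = \Gamma(S_m)$.

Now let $G$ be any finite quotient, and let $Y$ be a non-abelian chief factor of $G$.
The claim applies to $G/C_G(Y)$, so $G_1$ centralizes $Y$. Taking a chief series of $G$ through $G_1$,
we conclude that $G_1$ is solvable.
\end{proof}

To treat solvable groups we need many large primes $p$, in a given set, for which the numbers $p-1$ have a small
common multiple. Results of this kind go back to Prachar \cite{P} and to Adleman, Pomerance and Rumely \cite{APR}.
The following simple version suffices.

\begin{lem}\label{primes}
Let $\mathcal{P}$ be a set of primes of positive lower density in the primes, and let $r \ge 2$.
For every large $x$ there are distinct $p_1, \ldots, p_r \in \mathcal{P}$, all greater than $x^{1/2}$,
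such that $p_1 - 1, \ldots, p_r - 1$ have a common multiple $k$ with $1 \le k \le x^2$.
\end{lem}

\begin{proof}
Set $y = (\log x)^2$ and $z = x^{1/r}$. Suppose $p$ is a prime in $(x^{1/2}, x]$ such that $p-1$ has no prime factor
in $(y,z]$. Then $p$ avoids the class $0$ modulo every prime $\ell \le z$, and the class $1$ modulo every prime
$\ell \in (y,z]$. By Brun's upper bound sieve \cite[Theorem 2.2]{HR} and Mertens' theorem, the number of such $p$ is
\[
O\Big( x \prod_{\ell \le y} \Big(1 - \frac{1}{\ell}\Big) \prod_{y < \ell \le z} \Big(1 - \frac{2}{\ell}\Big) \Big)
= O\Big( \frac{x \log y}{(\log z)^2} \Big) = o\Big( \frac{x}{\log x} \Big).
\]
So, for some fixed $\eta > 0$, at least $\eta x/\log x$ primes $p \in \mathcal{P} \cap (x^{1/2},x]$ can be written as
$p = 1 + \ell m$ with $y < \ell \le z$. Here $m \le x/y$, so some value of $m$ occurs for at least $\eta \log x \ge r$
of these primes. Choose $r$ of them, $p_i = 1 + \ell_i m$, and take $k = m \ell_1 \cdots \ell_r \le x z^r = x^2$.
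\end{proof}

For a commutative ring $R$, let $\Aff(R)$ be the group of maps $x \mapsto ux + v$ with $u \in R^{\times}$ and $v \in R$.
We use a theorem of Groves \cite{Gv}, in the form given by Breuillard \cite{B}: if a finitely generated solvable group
is not virtually nilpotent, then some subgroup of finite index has a homomorphism to $\Aff(F)$, for some field $F$,
whose image is not virtually nilpotent.

\begin{prop}\label{solvable}
A finitely generated virtually solvable group with large abelian sections is virtually nilpotent.
\end{prop}

\begin{proof}
Suppose $\Gamma$ is a counterexample. After shrinking $\Gamma_0$, we have a homomorphism $\rho: \Gamma_0 \to \Aff(F)$
whose image is not virtually nilpotent. The linear parts of the maps in $\rho(\Gamma_0)$ form an infinite finitely generated
subgroup of $F^{\times}$, so one of them, say $\lambda$, has infinite order.
Since $\rho(\Gamma_0)$ is non-abelian, it contains a translation by some $b \ne 0$.
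Choose a finitely generated subring $R$ of $F$ such that $\rho(\Gamma_0) \le \Aff(R)$ and $b, \lambda - 1$ are units of $R$.

Let $O = \Z$ if $F$ has characteristic $0$. If $F$ has characteristic $p$, let $O = \F_p[\lambda]$; this is a polynomial
ring, since $\lambda$ has infinite order. In both cases $O \subseteq R$, and $\rho(\Gamma_0)$ contains the translations by
all elements of $Ob$.

Let $\mathcal{M}$ be a finite set of maximal ideals of $R$, and let $I$ be their intersection. Let $k$ be a positive common multiple
of the numbers $|R/\mathfrak{m}| - 1$ for $\mathfrak{m} \in \mathcal{M}$. We claim that
\begin{equation}\label{ideal}
|O/(O \cap I)| \le Ck^D.
\end{equation}
Let $N$ be the kernel of $\Gamma_0 \to \Aff(R/I)$, and let $G$ be the quotient of $\Gamma$ by the core of $N$.
Counting translations, and using that $b$ is a unit, we get $|G| \ge |O/(O \cap I)|$.

The group $G_0$ embeds in a finite direct product of groups $\Aff(R/\mathfrak{m})$, where each coordinate map is
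conjugation by an element of $\Gamma$, followed by $\rho$ and by reduction modulo some $\mathfrak{m} \in \mathcal{M}$.
Let $T$ be the subgroup of $G_0$ consisting of the elements which are translations in every coordinate.
Then the exponent of $G_0/T$ divides $k$. As a $G_0$-module, $T$ embeds in the direct sum of the translation groups
$R/\mathfrak{m}$. On each summand some element of $G_0$ acts as $\lambda$, and $\lambda - 1$ is a unit.
So $T$ has no trivial composition factor, and $T = [T,G_0] \le G_0'$. Therefore $e(G_0)$ divides $k$, and (\ref{ideal}) follows.

It remains to choose $\mathcal{M}$. Let $Q$ be the field of fractions of $O$. The Nullstellensatz, applied to $R \otimes_O Q$,
gives a homomorphism of $O$-algebras from $R$ to a finite extension $E$ of $Q$, of degree $n$ say.
Its image lies in $O_E[1/h]$ for some $0 \ne h \in O$, where $O_E$ is the integral closure of $O$ in $E$.
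For each prime $\pi$ of $O$ not dividing $h$, choose a prime of $O_E$ above $\pi$ and pull it back to $R$.
This gives a maximal ideal $\mathfrak{m}_{\pi}$ of $R$ such that $\mathfrak{m}_{\pi} \cap O = \pi O$, and $R/\mathfrak{m}_{\pi}$
has degree at most $n$ over $O/\pi O$.

In characteristic $p$, use all primes $\pi$ which divide $\lambda^{p^f} - \lambda$ but not $h$, and take $k = p^{n!f} - 1$.
Then (\ref{ideal}) gives $p^{p^f - \deg h} \le Cp^{Dn!f}$, which is false for large $f$.

In characteristic $0$, let $\mathcal{P}$ be the set of primes which split completely in $E$ and do not divide $h$.
It has positive density by Chebotarev's theorem, and $R/\mathfrak{m}_p = \F_p$ for $p \in \mathcal{P}$.
Fix $r > 4D$, and use the primes $p_1, \ldots, p_r$ and the integer $k$ of Lemma \ref{primes}. Then (\ref{ideal}) gives
\[
x^{r/2} \le p_1 \cdots p_r \le Cx^{2D},
\]
which is false for large $x$. This contradiction proves the proposition.
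\end{proof}

The next lemma is what allows us to pass from solvable groups to groups whose finite quotients are solvable.
It relies on Suprunenko's description \cite[\S\S 19--20]{Su} of a maximal solvable subgroup $L$ of $\GL(W)$ which is
irreducible and primitive, where $W$ is a finite vector space over $\F_p$. There are a power $q$ of $p$, an integer $r$
with $|W| = q^r$, and normal subgroups $A \le B \le M$ of $L$, with the following properties:
$A \cong \F_q^{\times}$; $L/M$ embeds in $\Aut(\F_q)$; $|B:A| \le r^2$; and $M/B$ embeds in $\Aut(B/A)$.
Since $B/A$ is generated by at most $2\log_2 r$ elements, we have
\[
|M:A| \le f(r), \quad \text{where } f(r) = r^{2 + 4\log_2 r}.
\]

\begin{lem}\label{linear}
For all $C, D \ge 1$ there is $k$ with the following property. Let $U$ be a finite vector space over $\F_p$, and let
$H \le \GL(U)$ be solvable and irreducible. If $H$ has an element of order at least $|U|^{1/D}/C$, then $H^{(k)} = 1$.
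\end{lem}

\begin{proof}
Choose a system of imprimitivity $U = W_1 \oplus \cdots \oplus W_j$ with $j$ maximal (possibly $j = 1$).
The stabilizer of $W = W_1$ acts irreducibly and primitively on $W$. Let $L$ be a maximal solvable subgroup of $\GL(W)$
containing its image. Then $H$ embeds in $L \wr S_j$, and $L$ is as described above.

We have $|U| = q^{rj}$ and $|L| \le q^2 f(r)$. So the hypothesis gives
\[
q^{rj/D - 2} \le C g(j) f(r).
\]
Since $q \ge 2$ and $\log(g(j)f(r)) = o(rj)$, the product $rj$ is bounded in terms of $C$ and $D$.
Now $A$ and $L/M$ are abelian, so $L$ has derived length at most $f(r) + 2$. Also $H$ is solvable, and $H \cap L^j$
has index at most $j!$ in $H$. Hence the derived length of $H$ is bounded.
\end{proof}

\begin{prop}\label{pronil}
If $\Gamma$ has large abelian sections, then it has a finite index normal subgroup $\Gamma_2$ all of whose finite
quotients are nilpotent.
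\end{prop}

\begin{proof}
By Proposition \ref{prosol} we may assume that $G_0$ is solvable for every finite quotient $G$.
Let $k$ be given by Lemma \ref{linear} for the constants $C, D$ of Definition \ref{def}.
We claim that $G_0^{(k+1)} = 1$ whenever $G$ is a primitive permutation group.

We may assume $G_0 \ne 1$. Then $G$ is of affine type. Thus $G = V \rtimes H$, where $V$ is a faithful irreducible
$\F_pH$-module, and $G_0 = V \rtimes H_0$ with $H_0 \lhd H$. We may also assume $H_0 \ne 1$, so that $[V,H_0] = V$.
Then $e(G_0) = e(H_0)$, and so $H_0$ has an element $x$ of order at least $(|V|/C)^{1/D}$.

By Clifford's theorem, $V = U_1 \oplus \cdots \oplus U_a$, where the $U_i$ are irreducible $H_0$-modules which are
translates of each other under $H$. The order of $x$ is at most the product of its orders on the $U_i$.
So on some $U_i$ it has order at least
\[
(|V|/C)^{1/(aD)} \ge |U_i|^{1/D}/C.
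\]
By Lemma \ref{linear}, $H_0^{(k)}$ acts trivially on this $U_i$. Being normal in $H$, it acts trivially on $V$.
The claim follows.

The group $\Gamma/\Gamma_0^{(k+1)}$ is virtually solvable and has large abelian sections.
By Proposition \ref{solvable} it is virtually nilpotent. So there are a finite index normal subgroup $\Gamma_2$ of $\Gamma$
and an integer $i$ with $\gamma_i(\Gamma_2) \le \Gamma_0^{(k+1)}$.

Now let $G$ be any finite quotient of $\Gamma$. By the claim, $\gamma_i(G_2)$ acts trivially on the cosets of every maximal
subgroup of $G$. So it lies in the Frattini subgroup $\Phi(G)$. By a theorem of Gasch\"utz, a normal subgroup of $G$ which is
nilpotent modulo $\Phi(G)$ is nilpotent. Hence $G_2$ is nilpotent. Finally, every finite quotient of $\Gamma_2$ is a quotient
of such a group $G_2$.
\end{proof}

We are ready for Theorem \ref{alg}. The appeal to Lazard's theorem below is modelled on Lubotzky and Mann \cite{LM}.
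We also use the standard fact that a finitely generated nilpotent group $X$ of Hirsch length $h$ satisfies $|X:X^p| = p^h$
for all large primes $p$. Here $X^p$ is the subgroup generated by the $p$th powers.

\begin{proof}
By Proposition \ref{pronil} we may assume that all finite quotients of $\Delta = \Gamma_0$ are nilpotent.
A characteristic subgroup $N$ of finite index in $\Delta$ is normal in $\Gamma$, so
\begin{equation}\label{exponent}
|\Delta:N| \le C \exp(\Delta/N)^D,
\end{equation}
where $\exp$ denotes the exponent of a group.

Take $N = \gamma_{j}(\Delta)\Delta^p$ with $p$ large. Then (\ref{exponent}) shows that $\Delta/\gamma_j(\Delta)$ has
Hirsch length at most $D$, for every $j$. Hence some factor $\gamma_i(\Delta)/\gamma_{i+1}(\Delta)$ is finite, of order $m$ say.

For a prime $p$, let $\Delta_p$ be the intersection of the normal subgroups of $p$-power index in $\Delta$.
Then $\Delta_p \lhd \Gamma$. Since $\Delta$ is residually finite and its finite quotients are nilpotent, $\bigcap_p \Delta_p = 1$.
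If $p$ does not divide $m$, then every finite $p$-quotient $P$ of $\Delta$ satisfies $\gamma_i(P) = \gamma_{i+1}(P)$,
and so $\gamma_i(P) = 1$. Thus $\gamma_i(\Delta) \le \Delta_p$ for these $p$. It follows that $\Gamma$ embeds in
\[
\Gamma/\gamma_i(\Delta) \times \prod_{p \mid m} \Gamma/\Delta_p.
\]
It therefore suffices to show that each $\Gamma/\Delta_p$ is virtually nilpotent.

Let $P$ be the pro-$p$ completion of $\Delta$, and let $D_n(P)$ be its dimension subgroups. Their preimages in $\Delta$ are
characteristic of finite index. We have $x^{p^j} \in D_n(P)$ whenever $x \in P$ and $p^j \ge n$, so $P/D_n(P)$ has exponent at most $pn$.
By (\ref{exponent}), $|P:D_n(P)| \le C(pn)^D$. This is less than $p^{n-1}$ for large $n$, so $D_n(P) = D_{n+1}(P)$ for some $n$.
By Lazard's theorem $P$ has finite rank, and is therefore linear over the $p$-adic integers; see \cite[Theorems 11.4 and 7.19]{DDMS}.

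Thus $\Delta/\Delta_p$ is a finitely generated linear group, of degree $d$ say. By Mal'cev's theorem \cite[Theorem 4.2]{W}
it is residually a linear group of degree $d$ over a finite field. These finite images are nilpotent, so by Zassenhaus' theorem
\cite[Theorem 3.7]{W} their derived lengths are bounded in terms of $d$. Hence $\Delta/\Delta_p$ is solvable.
By Proposition \ref{solvable}, $\Gamma/\Delta_p$ is virtually nilpotent.
\end{proof}

Theorem \ref{main}, and with it Corollary \ref{conj}, now follows quickly.

\begin{proof}
By Proposition \ref{reduce} and Theorem \ref{alg}, $\Gamma$ is virtually nilpotent. Let $\Delta$ be a torsion-free nilpotent
normal subgroup of finite index, and let $x_1, \ldots, x_h$ be a Mal'cev basis of $\Delta$. We may assume $h \ge 1$.
For a large prime $p$, the group $G = \Gamma/\Delta^p$ has order at least $p^h$. Every element of $\Delta/\Delta^p$ is represented
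by some $x_1^{a_1} \cdots x_h^{a_h}$ with $0 \le a_i < p$, so $\diam(G) = O(p)$. Hence $p^{h\alpha} = O(p)$, and $h \le 1/\alpha$.
\end{proof}

We turn to Theorem \ref{nogap}. Our examples are (locally finite)-by-cyclic, like the classical groups of B.H. Neumann \cite{N}.
They are built one finite layer at a time, in a way that keeps more and more elements of finite order;
compare the construction of periodic groups in \cite{OO}.

Consider a group $E$ with two marked generators $a, t$, and write $a_i = t^{-i}at^i$ and $K = \langle a_i : i \in \Z \rangle$.
We call $E$ \emph{$n$-admissible} if $t$ has infinite order, $K$ is finite, and $\langle a_0, \ldots, a_n \rangle \ne K$.
In this case $E = K \rtimes \langle t \rangle$.

\begin{lem}\label{step}
Let $E$ be $n$-admissible. Then there is an integer $j$ such that, for every large prime $p$, there are an $(n+1)$-admissible group
$\tilde{E}$ and an epimorphism $\phi: \tilde{E} \to E$ preserving the marked generators, with the following properties.

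(i) $V = \ker \phi$ is a non-trivial elementary abelian $p$-group of order at most $p^j$.

(ii) $\phi$ is injective on $\langle \tilde{a}_0, \ldots, \tilde{a}_n \rangle$.

(iii) On every non-zero quotient module of $V$, the order of the automorphism induced by $\tilde{t}$ is divisible by $p-1$.
\end{lem}

\begin{proof}
Let $B = \langle a_0, \ldots, a_n \rangle$ and $A = \langle a_0, \ldots, a_{n-1} \rangle$, where $A = 1$ if $n = 0$.
If $A = B$, then $B^t = A^t \le B$, so $t$ normalizes $B$ and $B = K$. Hence $A \ne B$.
Choose $m \ge 1$ such that $z = t^m$ is central in $E$.

Let $p$ be a prime not dividing $|K|$, and let $\lambda$ be a primitive root modulo $p$. The $E$-module
$W = W_{\lambda} = \F_p[E]/(z - \lambda)$ has dimension $m|K|$ and is free over $\F_p[K]$.
For $w \in C_W(A)$, let $K_w$ be the normal closure of $a$ in the subgroup $\langle a, wt \rangle$ of $W \rtimes E$.
Then $WK_w = WK$. Since $w$ centralizes $A$, induction on $i$ gives
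\begin{equation}\label{same}
(wt)^{-i} a (wt)^i = a_i \quad \text{for } 0 \le i \le n.
\end{equation}
In particular $B \le K_w$.

We claim that $K_w \cap W \ne 1$ for some $w$. Otherwise each $K_w$ is a complement to $W$ in $WK$ which contains $B$.
By the Schur--Zassenhaus theorem such complements have the form $K^u$ with $u \in C_W(B)$, so there are
$|C_W(B):C_W(K)|$ of them. If $K_w = K_{w'}$, then the element $(wt)(w't)^{-1} = ww'^{-1}$ of $W$ normalizes this complement.
Hence it centralizes the complement, and so it lies in $C_W(K)$. There are therefore at least $|C_W(A):C_W(K)|$ distinct groups $K_w$.
But
\[
\dim C_W(A) = m|K:A| > m|K:B| = \dim C_W(B),
\]
a contradiction. The claim follows.

Let $d = (n+2)|K| + 1$ and $j = dm|K|$. For large $p$ there are $d$ distinct primitive roots $\lambda_1, \ldots, \lambda_d$ modulo $p$.
Choose $w_i \in W_{\lambda_i}$ as in the claim. Now put $W = \bigoplus_i W_{\lambda_i}$ and $w = (w_1, \ldots, w_d)$, and define
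\[
\tilde{a} = a, \quad \tilde{t} = wt, \quad \tilde{E} = \langle \tilde{a}, \tilde{t} \rangle \le W \rtimes E.
\]
Let $\phi$ be the projection to $E$. The normal closure $\tilde{K}$ of $\tilde{a}$ in $\tilde{E}$ lies in $WK$, so it is finite,
and $V = \tilde{K} \cap W$. The module $V$ has a non-zero projection to each $W_{\lambda_i}$. So $z$ acts on $V$ diagonalizably, and its
eigenvalues are exactly $\lambda_1, \ldots, \lambda_d$. This gives (iii), and also $d \le \dim V \le j$, which gives (i).
Part (ii) follows from (\ref{same}).

Finally, let $\tilde{B} = \langle \tilde{a}_0, \ldots, \tilde{a}_{n+1} \rangle$. The subgroup $\tilde{B} \cap V$ has index at most $|K|$
in $\tilde{B}$, so it is generated by at most $(n+2)|K| < d$ elements. Hence $V \not\le \tilde{B}$, and $\tilde{E}$ is $(n+1)$-admissible.
\end{proof}

It remains to deduce Theorem \ref{nogap}.

\begin{proof}
Let $E_0 = (C_2 \times C_2) \rtimes \langle t \rangle$, where $t$ has infinite order and interchanges the two factors, and let $a$
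generate the first factor. This group is $0$-admissible. Applying Lemma \ref{step} repeatedly, we obtain $n$-admissible groups
$E_n = K_n \rtimes \langle t \rangle$ and epimorphisms $E_n \to E_{n-1}$, whose kernels $V_n$ are $p_n$-groups of order at most $p_n^{j_n}$.
Since $j_n$ is fixed before $p_n$ is chosen, we may arrange that $p_1 < p_2 < \cdots$, and that
\[
p_n - 1 \ge |K_{n-1}|\, p_n^{1/2}, \qquad \e(x) \le \frac{1}{2j_n + 3} \quad \text{for all } x \ge p_n.
\]

Let $\Gamma$ be the subgroup of $\varprojlim E_n$ generated by $a$ and $t$, with $S = \{1, a^{\pm 1}, t^{\pm 1}\}$.
Let $K$ be the normal closure of $a$ in $\Gamma$. Each $E_n$ is virtually cyclic, so $\Gamma$ is residually finite.
By part (ii) of Lemma \ref{step}, the subgroup $\langle a_0, \ldots, a_n \rangle$ of $\Gamma$ embeds in $K_n$.
Every finite subset of $K$ lies in a conjugate of such a subgroup, so $K$ is locally finite. It is also infinite, since each $V_n \ne 1$.
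Therefore $\Gamma$ is not virtually nilpotent.

The kernel of $\Gamma \to E_n$ lies in $K$. So its elements have finite order, and these orders involve only the primes $p_i$ with $i > n$.
Consequently, every finite quotient of $\Gamma$ factors through some $E_n$.

Let $G \ne 1$ be a finite quotient, and choose the least such $n$. Let $\bar{K}$ be the image of $K$ in $G$, and let $s = |G:\bar{K}|$.
The group $G/\bar{K}$ is cyclic and generated by the image of $t$, while $a$ maps to $1$ in it. Hence
\[
\diam(G) \ge \max(1, \lfloor s/2 \rfloor) \ge s/3.
\]
If $n = 0$ then $|G| \le 4s$, and we are done.

Suppose $n \ge 1$. Then the image $\bar{V}$ of $V_n$ in $G$ is non-trivial, so $|G| \ge p_n$.
In $G$ we have $t^s \in \bar{K}$, so $t^{s|K_{n-1}|}$ lies in $\bar{V}$ and centralizes it.
By part (iii) of Lemma \ref{step}, $p_n - 1$ divides $s|K_{n-1}|$. Thus $s \ge p_n^{1/2}$, and
\[
|G| \le s\,|K_{n-1}|\, p_n^{j_n} \le s\, p_n^{j_n + 1} \le s^{2j_n + 3}.
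\]
It follows that $|G|^{\e(|G|)} \le s \le 3 \diam(G)$.
\end{proof}

\bigskip

\section{Related problems}

Several questions remain open. The proof of Theorem \ref{nogap} controls only the normal subgroups of finite index, so we ask the following.

\begin{prob}
Does Corollary \ref{conj} remain true if the constant $\alpha$ in (\ref{flat}) is replaced by a function of $|\Gamma:L|$ which tends to $0$
slowly enough?
\end{prob}

For restricted classes of groups there may be a gap even when only quotients are considered.

\begin{prob}
How large can the diameters of all finite quotients be, in terms of their orders, for a solvable group or a linear group
which is not virtually nilpotent?
\end{prob}

Quantitative forms of Lemma \ref{primes}, along the lines of \cite{APR}, should be relevant here, as should the recent diameter bounds of
Eberhard, Maini, Sabatini and Tracey \cite{EMST}.

\begin{prob}
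Can the group in Theorem \ref{nogap} be chosen to be finitely presented?
\end{prob}

Theorem \ref{alg} fails for topologically finitely generated profinite groups. Indeed, every continuous finite quotient $G$ of the affine group
over the $p$-adic integers satisfies $|G| \le 2|G:G'|^2$.

\begin{prob}
Describe the topologically finitely generated profinite groups whose continuous finite quotients satisfy the inequality in Definition \ref{def}.
\end{prob}

Lastly, the Classification was used only in Proposition \ref{prosol}.

\begin{prob}
Find a proof of Theorem \ref{main} which does not depend on the Classification.
\end{prob}

\bigskip

\begin{thebibliography}{DDMS}

\bibitem[APR]{APR} L.M. Adleman, C. Pomerance and R.S. Rumely, On distinguishing prime numbers from composite numbers,
{\it Ann. of Math.} {\bf 117} (1983), 173--206.

\bibitem[B]{B} E. Breuillard, On uniform exponential growth for solvable groups,
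{\it Pure Appl. Math. Q.} {\bf 3} (2007), 949--967.

\bibitem[BGT]{BGT} E. Breuillard, B. Green and T. Tao, The structure of approximate groups,
{\it Publ. Math. IH\'ES} {\bf 116} (2012), 115--221.

\bibitem[BT]{BT} E. Breuillard and M.C.H. Tointon, Nilprogressions and groups with moderate growth,
{\it Adv. Math.} {\bf 289} (2016), 1008--1055.

\bibitem[DS]{DS} P. Diaconis and L. Saloff-Coste, Comparison techniques for random walk on finite groups,
{\it Ann. Probab.} {\bf 21} (1993), 2131--2156.

\bibitem[DDMS]{DDMS} J.D. Dixon, M.P.F. du Sautoy, A. Mann and D. Segal, {\it Analytic Pro-$p$ Groups}, 2nd edition,
Cambridge University Press, 1999.

\bibitem[EMST]{EMST} S. Eberhard, E. Maini, L. Sabatini and G. Tracey, Diameter bounds for arbitrary finite groups and applications,
arXiv:2604.15303.

\bibitem[Gr]{Gr} M. Gromov, Groups of polynomial growth and expanding maps,
{\it Publ. Math. IH\'ES} {\bf 53} (1981), 53--78.

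\bibitem[Gv]{Gv} J.R.J. Groves, Soluble groups with every proper quotient polycyclic,
{\it Illinois J. Math.} {\bf 22} (1978), 90--95.

\bibitem[Gu]{Gu} D. Guo, Uniformly almost flatness and solubility in finitely generated groups, arXiv:2604.16866.

\bibitem[GT]{GT} D. Guo and M. Tointon, Residually finite groups with uniformly almost flat quotients, preprint.

\bibitem[HR]{HR} H. Halberstam and H.-E. Richert, {\it Sieve Methods}, Academic Press, 1974.

\bibitem[KV]{KV} A. Khukhro and A. Valette, Expanders and box spaces,
{\it Adv. Math.} {\bf 314} (2017), 806--834.

\bibitem[LM]{LM} A. Lubotzky and A. Mann, On groups of polynomial subgroup growth,
{\it Invent. Math.} {\bf 104} (1991), 521--533.

\bibitem[N]{N} B.H. Neumann, Some remarks on infinite groups,
{\it J. London Math. Soc.} {\bf 12} (1937), 120--127.

\bibitem[OO]{OO} A.Yu. Olshanskii and D.V. Osin, Large groups and their periodic quotients,
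{\it Proc. Amer. Math. Soc.} {\bf 136} (2008), 753--759.

\bibitem[P]{P} K. Prachar, \"Uber die Anzahl der Teiler einer nat\"urlichen Zahl, welche die Form $p-1$ haben,
{\it Monatsh. Math.} {\bf 59} (1955), 91--97.

\bibitem[Sh]{Sh} A. Shalev, Probabilistically nilpotent groups,
{\it Proc. Amer. Math. Soc.} {\bf 146} (2018), 1529--1536.

\bibitem[ST]{ST} Y. Shalom and T. Tao, A finitary version of Gromov's polynomial growth theorem,
{\it Geom. Funct. Anal.} {\bf 20} (2010), 1502--1547.

\bibitem[Su]{Su} D.A. Suprunenko, {\it Matrix Groups}, Transl. Math. Monographs {\bf 45}, Amer. Math. Soc., 1976.

\bibitem[W]{W} B.A.F. Wehrfritz, {\it Infinite Linear Groups}, Springer, 1973.

\end{thebibliography}
\end{document}
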